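\documentclass[11pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{paragr}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newenvironment{tparagr}[1]{\begin{paragr}\textbf{#1.}}{\end{paragr}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zh}{{\widehat{\mathbb{Z}}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Ch}{\widehat{\mathcal{C}}}
\newcommand{\Dh}{\widehat{\Delta}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
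\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\cof}{cof}

\title[On the triangulations of finite spectra]{On the triangulations of the\\
homotopy category of finite spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the triangulations of the homotopy category of finite
spectra. We prove that there is only one up to exact equivalence, even if the
suspension functor is allowed to vary and neither the octahedral axiom nor the
existence of a model is assumed. The same holds for compact genuine
$G$-spectra, for every finite group $G$. When the usual suspension of finite
spectra is fixed, we show that the triangulations are in canonical bijection
with the units of the ring of profinite integers. We deduce that exactly two
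of them extend to the homotopy category of all spectra.
\end{abstract}

\maketitle

\section*{Introduction}

Triangulated categories were introduced in the early sixties by Puppe
(\cite{Puppe}) and Verdier (\cite{Verdier}). The example Puppe had in mind was
stable homotopy theory. In both definitions, the suspension functor and the
class of distinguished triangles are data added to a category. It is therefore
natural to ask how many such data a given category carries.

This problem was first studied by Heller in 1968 (\cite{Heller}). He showed
that, once the suspension is fixed, the triangulations form a torsor under a
group of natural automorphisms attached to the abelian envelope of Freyd
(\cite{Freyd}). This group is often non-trivial. One can always change the sign
of the third morphism of every distinguished triangle. More generally, as
observed by Balmer (\cite{Balmer}), one can twist this morphism by a natural
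automorphism of the identity. Triangulations can also be genuinely exotic:
Muro, Schwede and Strickland found some that come from no model category
(\cite{MSS}).

To our knowledge, the problem has remained open for the example that motivated
the theory, the homotopy category $\F$ of finite spectra. Here Heller's group
is defined in terms of all the morphisms of $\F$, which we are very far from
knowing. The classical uniqueness statements of stable homotopy theory take
the triangulation as given. This is the case of the axioms of Margolis
(\cite{MargolisBook}), of the rigidity theorem of Schwede (\cite{Schwede}),
according to which the triangulated category of spectra has a unique model,
and of its $2$-local equivariant version due to Patchkoria
(\cite{Patchkoria}). They do not exclude that $\F$ carries a second
triangulation, which might have no model or violate the octahedral axiom.

Let us explain how two triangulations of $\F$ can be compared without computing
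any homotopy group. Denote their suspensions by $\Sigma$ and $\Sigma'$. A
morphism $f : X \to Y$ extends to a distinguished triangle for each of them,
and by solving two extension problems one obtains a commutative diagram
\[
\begin{array}{ccccccc}
X & \xrightarrow{\ f\ } & Y & \longrightarrow & Z & \longrightarrow & \Sigma X \\
\big\Vert & & \big\Vert & & \big\downarrow & & \ \big\downarrow{\scriptstyle t} \\
X & \xrightarrow{\ f\ } & Y & \longrightarrow & Z' & \longrightarrow & \Sigma' X.
\end{array}
\]
The morphism $t$ depends on choices. These choices matter very little if $f$
behaves like a monomorphism and yet almost no morphism out of $X$ extends
along $f$. Such morphisms are provided by a theorem of Margolis and Lin
(\cite{MargolisEM}, \cite{Lin}): there is no non-zero morphism from an
Eilenberg--Mac Lane spectrum $H\Fp$ to a finite spectrum. Taking for $Y$ better
and better finite approximations of a Postnikov section of $X$, we obtain a
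sequence of morphisms $t$ which converges in the profinite topology. Its limit
depends on no choice, and is for this reason natural in $X$.

\bigskip

In this article, we solve the problem for finite spectra. There are three
results.

First, every triangulated category whose underlying category is equivalent
to $\F$ is equivalent to $\F$ as a triangulated category
(Theorem~\ref{thm:unique}). No assumption is made on the suspension functor,
and the octahedral axiom and the existence of a model are consequences. The
theorem holds more generally for compact genuine $G$-spectra, where $G$ is any
finite group.

Second, the triangulations of $\F$ for the usual suspension are in canonical
bijection with the group $\Zh^\times$ of profinite units
(Theorem~\ref{thm:classification}). There are thus uncountably many, of which
only two come from Balmer's construction. They can disagree on the isomorphism
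class of the cone of a morphism.

Third, these two are the only ones that extend to a triangulation of the
homotopy category of all spectra (Theorem~\ref{thm:extension}). We do not know
whether the extensions are unique.

Several ideas in the proofs come from earlier work. The morphisms $t$ are a
concrete form of Heller's natural automorphisms, although we will not need his
theorem. Removing choices by means of objects that admit no morphism in the
opposite direction is the principle behind the ample sequences of Orlov
(\cite{Orlov}). The passage from profinite to integral statements uses the
description of locally free modules by id\`eles (see \cite{Frohlich}). It
replaces a finite spectrum by another one in the same genus, a phenomenon
first studied by Freyd (\cite{Freyd}).

\bigskip

The plan is the following. In Section~1, we define comparisons between two
triangulations and compute their indeterminacy. In Section~2, we give a
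condition on an additive category under which any two triangulations agree
after profinite completion. In Section~3, we descend to the integers.
In Section~4, we check our hypotheses for $G$-spectra and obtain the uniqueness
theorem. Section~5 contains an auxiliary computation of natural endomorphisms,
which relies on the contractibility of certain posets. In Section~6, we
classify the triangulations of $\F$, and we close with a question on all
spectra.

\bigskip

We will denote by $\Zh$ the profinite completion of $\Z$ and by
$\Ad = \Zh \otimes \Q$ the ring of finite ad\`eles. The ring $\Zh$ is
faithfully flat over $\Z$. The sphere spectrum will be denoted by $S$, the
Spanier--Whitehead dual of $X$ by $DX$, the cone of multiplication by an
integer $r$ on $X$ by $X/r$, and mapping spectra by $\map$.

\section{Comparisons between triangulations}

\begin{tparagr}{Triangulations}\label{par:triang}
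Let $\C$ be an additive category and let $\Sigma$ be a self-equivalence
of~$\C$. A \emph{$\Sigma$-triangle} $(f, g, h)$ is a diagram
\[ X \xrightarrow{f} Y \xrightarrow{g} Z \xrightarrow{h} \Sigma X. \]
A \emph{triangulation} of $(\C, \Sigma)$ is a class $\Delta$ of
$\Sigma$-triangles satisfying the following axioms:
\begin{itemize}
\item[(TR1)] $\Delta$ is closed under isomorphisms, it contains the triangles
$(\id_X, 0, 0)$ with third object zero, and every morphism is the first
morphism of a triangle of $\Delta$;
\item[(TR2)] $(f, g, h)$ is in $\Delta$ if and only if $(g, h, -\Sigma f)$ is;
\item[(TR3)] every commutative square between the first morphisms of two
triangles of $\Delta$ extends to a morphism of triangles.
\end{itemize}
We do \emph{not} require the octahedral axiom. We will call the pair
$(\Sigma, \Delta)$ a \emph{triangulated structure} on $\C$.

Recall two consequences of these axioms (see Section~1.1 of \cite{Neeman}). Two
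triangles of $\Delta$ with the same first morphism $f : X \to Y$ are isomorphic
by an isomorphism which is the identity on $X$ and $Y$. If $(f, g, h)$ is in
$\Delta$, then the functors $\Hom(W, -)$ and $\Hom(-, W)$ send
\[ X \xrightarrow{f} Y \xrightarrow{g} Z \xrightarrow{h} \Sigma X
\xrightarrow{\Sigma f} \Sigma Y \]
to exact sequences, for every object $W$.
\end{tparagr}

\begin{tparagr}{Equivalent structures}\label{par:transport}
Let $(\Sigma, \Delta)$ be a triangulated structure on $\C$, let $\Phi$
and~$\Sigma'$ be self-equivalences of $\C$, and let
$\sigma : \Phi\Sigma \to \Sigma'\Phi$ be a natural isomorphism. The
$\Sigma'$-triangles isomorphic to $(\Phi f, \Phi g, \sigma_X \Phi h)$ for some
$(f, g, h)$ in $\Delta$ form a triangulation $\Delta'$ of $(\C, \Sigma')$,
called the \emph{transport} of $\Delta$ along $(\Phi, \sigma)$. In this
situation, $(\Phi, \sigma)$ is an exact equivalence, and we will say that
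$(\Sigma, \Delta)$ and $(\Sigma', \Delta')$ are \emph{equivalent}.
\end{tparagr}

\begin{tparagr}{Extension of scalars}
If $R$ is a commutative ring, we will denote by $\C_R$ the category having the
same objects as $\C$ and whose groups of morphisms are
\[ \Hom_R(X, Y) = \Hom(X, Y) \otimes R. \]
Its morphisms will be called \emph{morphisms over $R$}. An additive endofunctor
of $\C$ extends to an $R$-linear endofunctor of $\C_R$, denoted by the same
letter. If $R$ is flat over $\Z$, the sequences of
paragraph~\ref{par:triang} remain exact over $R$. We set $\Ch = \C_\Zh$.
\end{tparagr}

Until the end of this section, $(\Sigma, \Delta)$ and $(\Sigma', \Delta')$ are
two triangulated structures on~$\C$, and $R$ is either $\Z$ or $\Zh$.

\begin{tparagr}{Comparisons}\label{par:comparison}
Let $f : X \to Y$ be a morphism of $\C$. Choose triangles $(f, g, h)$
in~$\Delta$ and $(f, g', h')$ in $\Delta'$, with third objects $Z$ and $Z'$. A
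morphism $t : \Sigma X \to \Sigma' X$ over $R$ is a \emph{comparison for $f$},
from $\Delta$ to $\Delta'$, if there exists $c : Z \to Z'$ over $R$ such that
\[ cg = g' \quad\text{and}\quad h'c = th. \]
By paragraph~\ref{par:triang}, this does not depend on the chosen triangles.

Comparisons exist, already over $\Z$. Indeed, $g'f = 0$ gives a morphism $c$
with $cg = g'$, and $h'cg = 0$ gives a morphism $t$ with $th = h'c$. The
identity of $\Sigma X$ is a comparison from $\Delta$ to $\Delta$. The composite
of comparisons for $f$ from $\Delta$ to $\Delta'$ and from $\Delta'$
to $\Delta''$ is a comparison for $f$ from $\Delta$ to $\Delta''$.

If $f_1 : X_1 \to Y_1$ and $f_2 : X_2 \to Y_2$ are morphisms of $\C$, we define
a subgroup of $\Hom_R(\Sigma X_1, \Sigma' X_2)$ by
\[
N(f_1, f_2) = \{\, t \mid (\Sigma' f_2)\, t = 0 \,\}
+ \Hom_R(\Sigma Y_1, \Sigma' X_2)\,\Sigma f_1.
\]
We will write $N(f)$ for $N(f, f)$. By flatness, the subgroup for $R = \Zh$ is
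obtained from the subgroup for $R = \Z$ by tensoring with $\Zh$.
\end{tparagr}

\begin{lemma}\label{lemma:square}
Let $u : X_1 \to X_2$ and $v : Y_1 \to Y_2$ be morphisms of $\C$ such that
$f_2u = vf_1$. If $t_1$ and $t_2$ are comparisons for $f_1$ and $f_2$, then
\[ (\Sigma' u)\, t_1 - t_2\, \Sigma u \in N(f_1, f_2). \]
\end{lemma}

\begin{proof}
We use the notation of the previous paragraph, with indices. By (TR3), the
square extends to morphisms of triangles $(u, v, w)$ for $\Delta$ and
$(u, v, w')$ for $\Delta'$. Set $d = w'c_1 - c_2w$. We have
\[ dg_1 = w'g'_1 - c_2g_2v = g'_2v - g'_2v = 0, \]
so that $d = kh_1$ for some $k : \Sigma X_1 \to Z'_2$. On the other hand,
\[ h'_2d = (\Sigma' u)h'_1c_1 - t_2h_2w
= \big((\Sigma' u)\,t_1 - t_2\,\Sigma u\big)h_1. \]
The morphism $(\Sigma' u)\,t_1 - t_2\,\Sigma u - h'_2k$ thus vanishes on $h_1$,
and so factors through $\Sigma f_1$. Since $(\Sigma' f_2)h'_2 = 0$, this proves
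the lemma.
\end{proof}

\begin{lemma}\label{lemma:coset}
The comparisons for a morphism $f$ form a coset of $N(f)$.
\end{lemma}

\begin{proof}
By the previous lemma, two comparisons differ by an element of $N(f)$.
Conversely, an element of $N(f)$ can be written $h'k + l\,\Sigma f$. If
$(c, t)$ satisfies the equations of paragraph~\ref{par:comparison}, then so does
$(c + kh,\ t + h'k + l\,\Sigma f)$.
\end{proof}

\section{Uniqueness after profinite completion}

\begin{tparagr}{Categories of finite type}
We will say that an additive category is \emph{of finite type} if its groups of
morphisms are finitely generated. In this section, $\C$ is such a category. The
groups of morphisms of $\Ch$ are then the profinite completions of those
of $\C$.

If $(\Sigma, \Delta)$ is a triangulated structure on $\C$, we will denote by
$\Dh$ the class of $\Sigma$-triangles of $\Ch$ which are isomorphic in $\Ch$
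to a triangle of $\Delta$.
\end{tparagr}

\begin{lemma}\label{lemma:descent}
Let $(\Sigma, \Delta)$ be a triangulated structure on $\C$.
\begin{enumerate}
\item The class $\Dh$ satisfies \textup{(TR3)} in $\Ch$.
\item A $\Sigma$-triangle of $\C$ which belongs to $\Dh$ belongs to $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We can assume that the two triangles are in $\Delta$. The group of
morphisms between them maps onto the group of commutative squares between their
first morphisms. These two groups are kernels of linear maps between sums of
groups of morphisms. By flatness, tensoring them with $\Zh$ gives the
corresponding groups for $\Ch$, and the map remains surjective.

(2) Let $(f, g, h)$ be such a triangle and choose $(f, g_1, h_1)$ in $\Delta$.
By (1), the linear equations $cg = g_1$ and $h_1c = h$ have a solution over
$\Zh$. By faithful flatness, they have a solution $c$ in $\C$. The five lemma
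shows that $\Hom(W, c) \otimes \Zh$ is bijective for every $W$. Hence so is
$\Hom(W, c)$, and $(\id, \id, c)$ is an isomorphism of triangles of $\C$.
\end{proof}

\begin{tparagr}{One-way morphisms}
Let $W$ and $V$ be objects of $\C$ and let $r \ge 1$ be an integer. We will say
that a morphism $a : X \to A$ of $\C$ is \emph{$(W, V, r)$-one-way} if
\begin{itemize}
\item the map $\Hom(W, X) \to \Hom(W, A)$ is injective;
\item the image of the map $\Hom(A, V) \to \Hom(X, V)$ is contained in
$r\Hom(X, V)$.
\end{itemize}
Both conditions then also hold over $\Zh$. We will say that $\C$ \emph{has
enough one-way morphisms} if, for all $X$, $W$, $V$ and $r$, there exists a
$(W, V, r)$-one-way morphism with source~$X$. Note that this condition makes no
reference to a triangulated structure.
\end{tparagr}

\begin{thm}\label{thm:profinite}
Let $\C$ be an additive category of finite type having enough one-way
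morphisms, and let $(\Sigma, \Delta)$ and $(\Sigma', \Delta')$ be two
triangulated structures on $\C$. There exists a unique natural isomorphism
$\theta : \Sigma \to \Sigma'$ over $\Zh$ such that $(f, g, \theta_X h)$ is in
$\Dh'$ for every $(f, g, h)$ in $\Delta$. Moreover, a $\Sigma'$-triangle
$(f, g, h')$ of $\C$ is in $\Delta'$ if and only if $(f, g, \theta_X^{-1}h')$
is in $\Dh$.
\end{thm}

\begin{proof}
All comparisons in this proof are over $\Zh$. We first show that every object
has a unique universal comparison. We then prove that these are natural and
invertible, and we finally identify the triangles.

\medskip
\noindent1. \emph{There is a unique $\theta_X$ which is a comparison for every
morphism with source $X$}
\smallskip

Set $H = \Hom_\Zh(\Sigma X, \Sigma' X)$. For every $r \ge 1$, choose a
$(\Sigma'^{-1}\Sigma X, \Sigma^{-1}\Sigma' X, r)$-one-way morphism
$a_r : X \to A_r$ and a comparison $t_r$ for $a_r$. Composition with
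$\Sigma' a_r$ is injective on~$H$, and the elements of $H$ that factor through
$\Sigma a_r$ lie in $rH$. In particular, $N(a_r) \subset rH$. Since
$\bigcap_r rH = 0$, uniqueness follows from Lemma~\ref{lemma:coset}.

Let $f : X \to Y$ be a morphism of $\C$ and let $t$ be a comparison for $f$.
Let $s$ be a comparison for $b = (f, a_r) : X \to Y \oplus A_r$. The two
projections give commutative squares from $b$ to $f$ and from $b$ to $a_r$. By
Lemma~\ref{lemma:square}, we have
\[ s - t \in N(b, f) \quad\text{and}\quad s - t_r \in N(b, a_r). \]
Both groups are contained in $N(f) + rH$. Hence
\begin{equation}\label{eq:approx}
t_r - t \in N(f) + rH.
\end{equation}
Taking $f = a_{r'}$, where $r'$ is a multiple of $r$, we get
$t_r - t_{r'} \in rH$. Since $H = \varprojlim H/rH$, there exists $\theta_X$ in
$H$ congruent to $t_r$ modulo $rH$ for every $r$. By \eqref{eq:approx}, the
class of $\theta_X - t$ in $H/N(f)$ is divisible by every integer. But $H/N(f)$
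is the profinite completion of a finitely generated abelian group, so this
class is zero. By Lemma~\ref{lemma:coset}, $\theta_X$ is a comparison for $f$.

\medskip
\noindent2. \emph{The morphisms $\theta_X$ are natural}
\smallskip

Let $u : X_1 \to X_2$ be a morphism of $\C$ and let $r \ge 1$. Choose a
morphism $a : X_2 \to A$ which is
$(\Sigma'^{-1}\Sigma X_1, \Sigma^{-1}\Sigma' X_2, r)$-one-way. Applying
Lemma~\ref{lemma:square} to the square $(u, \id_A)$ from $au$ to $a$, we get
\[ (\Sigma' u)\,\theta_{X_1} - \theta_{X_2}\,\Sigma u \in N(au, a)
\subset r\Hom_\Zh(\Sigma X_1, \Sigma' X_2). \]
As $r$ is arbitrary, this difference is zero. Naturality with respect to the
morphisms of $\Ch$ follows by linearity.

\medskip
\noindent3. \emph{The morphisms $\theta_X$ are invertible}
\smallskip

Exchanging the two structures, we obtain $\theta'_X : \Sigma' X \to \Sigma X$.
Both $\theta'_X\theta_X$ and the identity are comparisons from $\Delta$ to
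$\Delta$ for every morphism with source $X$. They are equal by the first step.
In the same way, $\theta_X\theta'_X$ is the identity.

\medskip
\noindent4. \emph{Identification of the triangles}
\smallskip

Let $(f, g, h)$ be in $\Delta$ and let $(f, g', h')$ be in $\Delta'$. Since
$\theta_X$ is a comparison for $f$, there is a morphism of triangles
$(\id, \id, c)$ from $(f, g, \theta_Xh)$ to $(f, g', h')$ over $\Zh$. By the
previous two steps and the five lemma, it is an isomorphism. The operation
$(f, g, h) \mapsto (f, g, \theta_Xh)$ preserves and reflects isomorphisms of
triangles, and so it maps $\Dh$ bijectively onto $\Dh'$. The last assertion of
the theorem now follows from Lemma~\ref{lemma:descent}(2).

Finally, if $\theta$ is any natural isomorphism as in the statement, then
Lemma~\ref{lemma:descent}(1) shows that $\theta_X$ is a comparison for every
morphism with source $X$. It is thus unique.
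\end{proof}

We will call $\theta$ the \emph{comparison isomorphism} from $\Delta$ to
$\Delta'$. By the theorem, $\Delta$, $\Sigma'$ and $\theta$ determine
$\Delta'$.

\section{Descent to the integers}

In this section, $\C$ is an idempotent complete additive category of finite
type and $\Sigma$ is a self-equivalence of $\C$.

\begin{tparagr}{Gluing morphisms}\label{par:gluing}
For every finitely generated abelian group $M$, the sequence
\[ 0 \to M \to (M \otimes \Zh) \oplus (M \otimes \Q) \to M \otimes \Ad \to 0 \]
is exact. A morphism of $\C$ is therefore the same thing as a morphism over
$\Zh$ and a morphism over $\Q$ which agree over $\Ad$. It is invertible if and
only if its two components are.
\end{tparagr}

\begin{lemma}\label{lemma:twist}
Let $X$ be an object of $\C$ and let $u$ be an automorphism of $X$ over $\Ad$.
There exist an object $X'$, an isomorphism $\varphi : X' \to X$ over $\Zh$ and
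an isomorphism $\psi : X' \to X$ over $\Q$ such that $\varphi = u\psi$ over
$\Ad$.
\end{lemma}

\begin{proof}
Set $\Lambda = \End(X)$ and $\Lambda_R = \Lambda \otimes R$. Consider the right
$\Lambda$-module
\[ M = \{\, (a, b) \in \Lambda_\Zh \times \Lambda_\Q \mid
a = ub \text{ in } \Lambda_\Ad \,\}. \]
Let $L$ be the image of $\Lambda_\Zh$ in $\Lambda_\Ad$. By the previous
paragraph, $\Lambda_\Ad = \Lambda_\Q + L$, and $L_0 = \Lambda_\Q \cap L$ is the
image of $\Lambda$. Choose an integer $e \ge 1$ such that $eu$ and $eu^{-1}$
lie in $L$. Then
\[ eL \subset u^{-1}L \subset e^{-1}L. \]

The projection $M \to \Lambda_\Q$ has finite kernel, and its image
$\Lambda_\Q \cap u^{-1}L$ lies between $eL_0$ and $e^{-1}L_0$. Hence $M$ is a
finitely generated abelian group and $M \otimes \Q \to \Lambda_\Q$ is
bijective.

We have $\Lambda_\Ad = \Lambda_\Q + eL$, and so
$\Lambda_\Ad = u\Lambda_\Q + L$. The other projection thus fits in an exact
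sequence
\[ 0 \to M \to \Lambda_\Zh \to \Lambda_\Ad/u\Lambda_\Q \to 0. \]
The last term is a $\Q$-vector space, so that
$M/rM \to \Lambda_\Zh/r\Lambda_\Zh$ is bijective for every $r \ge 1$. Hence
$M \otimes \Zh \to \Lambda_\Zh$ is bijective.

By faithful flatness, the finitely presented $\Lambda$-module $M$ is
projective. Since $\C$ is idempotent complete, $M$ is isomorphic to
$\Hom(X, X')$ for some direct summand $X'$ of a finite power of $X$. On such
summands, $\Hom_R(X, -)$ is a fully faithful functor to $\Lambda_R$-modules,
for every $R$. Our two bijections therefore come from isomorphisms $\varphi$
and $\psi$, and $\varphi = u\psi$ by definition of $M$.
\end{proof}

\begin{tparagr}{Rationally split categories}\label{par:split}
We will say that $(\C, \Sigma)$ is \emph{rationally split} if there exists an
object $P$ such that, setting $P_n = \Sigma^nP$ for $n$ in $\Z$,
\begin{itemize}
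\item $\Hom_\Q(P_m, P_n) = 0$ for $m \neq n$;
\item every object of $\C_\Q$ is a retract of a finite direct sum of objects
$P_n$.
\end{itemize}
Suppose that this is the case. Let $R$ be a commutative $\Q$-algebra and let
$F$, $F'$ be additive endofunctors of $\C$. A natural transformation $F \to F'$
over $R$ then amounts to a family of morphisms $FP_n \to F'P_n$ over $R$, each
compatible with the endomorphisms of $P_n$. It is invertible if and only if all
these morphisms are.
\end{tparagr}

\begin{prop}\label{prop:realization}
Suppose that $(\C, \Sigma)$ is rationally split. Let $\Sigma'$ be a
self-equivalence of $\C$ and let $\theta : \Sigma \to \Sigma'$ be a natural
isomorphism over $\Zh$. There exist a self-equivalence~$\Phi$ of $\C$, a
natural isomorphism $\sigma : \Phi\Sigma \to \Sigma'\Phi$ over $\Z$ and a
natural isomorphism $\varphi : \Phi \to \id$ over $\Zh$ such that, for every
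object $X$,
\[ (\Sigma'\varphi_X)\,\sigma_X = \theta_X\,\varphi_{\Sigma X}. \]
\end{prop}

\begin{proof}
We first construct a natural isomorphism $\rho : \Sigma \to \Sigma'$ over $\Q$.
Let $E_n$ be the finite-dimensional vector space of morphisms
$\Sigma P_n \to \Sigma' P_n$ over $\Q$ which are compatible with the
endomorphisms of $P_n$. Fix a prime $p$. The corresponding space over $\Q_p$ is
$E_n \otimes \Q_p$, and it contains an isomorphism, namely the image of
$\theta_{P_n}$. An element $x$ of one of these spaces is invertible if and only
if the linear map $\Hom(\Sigma P_n \oplus \Sigma' P_n, x)$ has non-zero
determinant. This determinant is a polynomial with rational coefficients in the
coordinates of $x$. It is not the zero polynomial, and so it does not vanish at
some point of $E_n$. Choosing such a point for every $n$, we obtain $\rho$.

Next, there exists a natural automorphism $u$ of the identity over $\Ad$ such
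that
\begin{equation}\label{eq:cocycle}
u_{\Sigma X} = (\Sigma u_X)\,\theta_X^{-1}\rho_X.
\end{equation}
Indeed, take for $u_{P_0}$ the identity. Equation \eqref{eq:cocycle} for the
objects $X = P_n$ determines all the $u_{P_n}$, by induction in both
directions. Since $\Sigma$ is fully faithful and $\theta^{-1}\rho$ is natural,
each $u_{P_n}$ is a central unit of $\End(P_n) \otimes \Ad$. By
paragraph~\ref{par:split}, these units define $u$. The two sides of
\eqref{eq:cocycle} are natural in $X$, so they agree for every object.

For every $X$, Lemma~\ref{lemma:twist} applied to $u_X$ gives an object
$\Phi X$ and isomorphisms $\varphi_X, \psi_X : \Phi X \to X$, over $\Zh$ and
$\Q$ respectively, with $\varphi_X = u_X\psi_X$. As $u$ is natural, we have
\[ \varphi_Y^{-1}f\varphi_X = \psi_Y^{-1}f\psi_X \]
for every $f : X \to Y$ over $\Ad$. By paragraph~\ref{par:gluing}, these two
formulas glue to bijections $\Hom(X, Y) \to \Hom(\Phi X, \Phi Y)$. We thus get
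a fully faithful functor $\Phi$ for which $\varphi$ and $\psi$ are natural.

Let $Y$ be an object. Lemma~\ref{lemma:twist} applied to $u_Y^{-1}$ gives an
object $X$ and isomorphisms $\varphi', \psi' : X \to Y$ with
$\varphi' = u_Y^{-1}\psi'$. Then $\varphi'\varphi_X = \psi'\psi_X$ over $\Ad$,
so that $\Phi X$ is isomorphic to $Y$ in $\C$. Hence $\Phi$ is an equivalence.

Finally, by naturality of $\theta$, equation \eqref{eq:cocycle} can be written
$(\Sigma' u_X)^{-1}\theta_X u_{\Sigma X} = \rho_X$. This says that the natural
isomorphisms
\[ (\Sigma'\varphi_X)^{-1}\,\theta_X\,\varphi_{\Sigma X}
\quad\text{and}\quad
(\Sigma'\psi_X)^{-1}\,\rho_X\,\psi_{\Sigma X} \]
agree over $\Ad$. They glue to the desired $\sigma_X$.
\end{proof}

\begin{thm}\label{thm:abstract}
Let $\C$ be an idempotent complete additive category of finite type having
enough one-way morphisms. Let $(\Sigma, \Delta)$ be a triangulated structure on
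$\C$ such that $(\C, \Sigma)$ is rationally split.
\begin{enumerate}
\item For every self-equivalence $\Sigma'$ of $\C$, the comparison isomorphism
defines a bijection from the triangulations of $(\C, \Sigma')$ to the natural
isomorphisms $\Sigma \to \Sigma'$ over $\Zh$.
\item Every triangulated structure on $\C$ is equivalent to $(\Sigma, \Delta)$.
\end{enumerate}
\end{thm}

\begin{proof}
The map of (1) is injective by Theorem~\ref{thm:profinite}. Let
$\theta : \Sigma \to \Sigma'$ be a natural isomorphism over $\Zh$. Let $\Phi$,
$\sigma$ and $\varphi$ be given by the previous proposition, and let $\Delta'$
be the transport of $\Delta$ along $(\Phi, \sigma)$. If $(f, g, h)$ is in
$\Delta$, we have
\[ (\Sigma'\varphi_X)\,\sigma_X\,\Phi h = \theta_X\,\varphi_{\Sigma X}\,\Phi h
= \theta_X\, h\,\varphi_Z. \]
Thus $\varphi$ is an isomorphism over $\Zh$ from
$(\Phi f, \Phi g, \sigma_X\Phi h)$ to $(f, g, \theta_Xh)$. It follows that
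$\theta$ is the comparison isomorphism from $\Delta$ to $\Delta'$. This
proves (1). It also shows that every triangulation of $(\C, \Sigma')$ is a
transport of $\Delta$, which is (2).
\end{proof}

\section{The uniqueness theorem for finite spectra}

\begin{tparagr}{Compact $G$-spectra}\label{par:G}
In this section, $G$ is a finite group. We will denote by $\F_G$ the homotopy
category of compact genuine $G$-spectra, that is, the thick subcategory
generated by the orbits $G/K_+$. It is idempotent complete. For the trivial
group, it is the category $\F$. We will use the following three results.
\begin{enumerate}
\item[(a)] For all subgroups $K$ and $L$ of $G$, the fixed point spectrum
$(\Sigma^\infty G/L_+)^K$ is a finite wedge of spectra
$\Sigma^\infty B\Gamma_+$, where the groups $\Gamma$ are finite. This is the
tom Dieck splitting (see Chapter~V of \cite{LMS}).
\item[(b)] Every rational Mackey functor is projective, and morphisms between
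rational $G$-spectra correspond bijectively to morphisms between their graded
homotopy Mackey functors (Appendix~A of \cite{GM}).
\item[(c)] For every prime $p$ and every pointed space $T$, we have
$\map(H\Fp, \Sigma^\infty T) = 0$. For $T$ a finite complex, which is all we
need when $G$ is trivial, this is the theorem of Margolis and Lin
(\cite{MargolisEM}, \cite{Lin}). In general, one can replace the target by its
$p$-localization, which is harmonic by a theorem of Hopkins and Ravenel
(\cite{HR}), whereas $H\Fp$ is dissonant (Section~4 of \cite{Ravenel}).
\end{enumerate}
By (a), the groups $\pi_n^K(G/L_+)$ are zero for $n < 0$, finitely generated
for $n = 0$ and finite for $n > 0$. Hence $\F_G$ is of finite type, and its
objects are bounded below and have finite-dimensional total rational homotopy.

Let $P$ be the wedge of the $G/K_+$. For every $X$ in $\F_G$, there is a
morphism to $X$ from a finite wedge of shifts of $P$ which is surjective on
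rational homotopy Mackey functors. By (b), it has a section over $\Q$. It
follows that $\F_G$, with its usual suspension, is rationally split.
\end{tparagr}

\begin{lemma}\label{lemma:lin}
Let $V$ be a compact $G$-spectrum. Let $B$ be a $G$-spectrum having finitely
many non-zero homotopy Mackey functors, each killed by a positive integer. Then
$\map(B, V) = 0$.
\end{lemma}

\begin{proof}
The $G$-spectrum $B$ is a finite extension of shifts of Eilenberg--Mac Lane
spectra $HM$, where $M$ is killed by a prime. We can thus assume that $B = HM$
and $pM = 0$. Denote by $H\Fp \otimes B$ the tensor of $B$ with the ordinary
spectrum $H\Fp$. It is connective, and the unit $B \to H\Fp \otimes B$ induces
an isomorphism on $\pi_0$. Truncation therefore exhibits $B$ as a retract of
$H\Fp \otimes B$.

It remains to see that $\map(H\Fp \otimes Y, V) = 0$ for every
$G$-spectrum~$Y$. The class of such $Y$ is closed under shifts and colimits, so
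we can assume that $Y = G/K_+$. Our spectrum is then $\map(H\Fp, V^K)$. By (a),
$V^K$ lies in the thick subcategory generated by suspension spectra, and we
conclude by (c).
\end{proof}

\begin{prop}\label{prop:oneway}
The category $\F_G$ has enough one-way morphisms.
\end{prop}

\begin{proof}
Let $X$, $W$, $V$ be objects of $\F_G$ and let $r \ge 1$. Choose $m$ such that
$W$ is a retract of a finite $G$-spectrum with cells of dimension at most $m$.
We define a sequence
\[ X = A_0 \to A_1 \to A_2 \to \cdots \]
in $\F_G$ as follows: $A_{j+1}$ is obtained from $A_j$ by attaching finitely
many cells of dimension $m + j + 2$ along generators of the groups
$\pi^K_{m+j+1}(A_j)$. The homotopy colimit $B$ of this sequence is bounded
below and has no homotopy above degree $m$.

The fiber of $X \to A_j$ has no homotopy in degrees at most $m$, and so
receives no non-zero morphism from $W$. Hence
$\Hom(W, X) \to \Hom(W, A_j)$ is injective for every $j$.

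The homotopy Mackey functors of $B/r$ are killed by $r^2$. By the previous
lemma,
\[ \Hom(B, V/r) \cong \Hom(\Sigma^{-1}B/r, V) = 0. \]
This group maps onto $\varprojlim_j \Hom(A_j, V/r)$, which is thus zero. As the
groups $\Hom(A_j, V/r)$ are finite, the map
$\Hom(A_j, V/r) \to \Hom(X, V/r)$ is zero for $j$ large enough. For such
a~$j$, a morphism $X \to V$ that factors through $A_j$ vanishes in $V/r$, and
is hence divisible by~$r$. The morphism $X \to A_j$ is therefore
$(W, V, r)$-one-way.
\end{proof}

\begin{thm}\label{thm:unique}
Let $G$ be a finite group. Every triangulated structure on the category $\F_G$
is equivalent to the usual one. In particular, this holds for the homotopy
category $\F$ of finite spectra.
\end{thm}

\begin{proof}
By paragraph~\ref{par:G} and Proposition~\ref{prop:oneway}, the hypotheses of
Theorem~\ref{thm:abstract} are satisfied.
\end{proof}

\begin{coro}
Every triangulated structure on $\F_G$ satisfies the octahedral axiom and comes
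from a stable $\infty$-category.
\end{coro}

\begin{proof}
These two properties are invariant under exact equivalences.
\end{proof}

For torsion spectra, no completion is needed and the conclusion is stronger.

\begin{coro}
Let $\C$ be a thick subcategory of $\F$ consisting of rationally trivial
spectra, with its usual structure $(\Sigma, \Delta)$. For every triangulated
structure $(\Sigma', \Delta')$ on $\C$, there exists a unique natural
isomorphism $\Sigma \to \Sigma'$ making the identity of $\C$ an exact functor.
\end{coro}

\begin{proof}
The groups of morphisms of $\C$ are finite, so that $\Ch = \C$. By
Theorem~\ref{thm:profinite}, it suffices to show that $\C$ has enough one-way
morphisms. Let $X$, $W$, $V$ be objects of $\C$ and let $r \ge 1$. Set
$E = DX \wedge X$ and let $\eta : S \to E$ be the unit. Choose in $\F$ a
$(W \wedge DE, V, r)$-one-way morphism $a : X \to A$. The object $A \wedge E$
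is in $\C$, and we claim that
\[ (a \wedge E)(X \wedge \eta) = (A \wedge \eta)\,a : X \to A \wedge E \]
is $(W, V, r)$-one-way. The left-hand side is injective on $\Hom(W, -)$, since
$X \wedge \eta$ is a split monomorphism and $\Hom(W, a \wedge E)$ identifies
with $\Hom(W \wedge DE, a)$. The right-hand side factors through $a$, which
gives the second condition.
\end{proof}

\section{Natural endomorphisms of the identity}

In order to make the bijection of Theorem~\ref{thm:abstract} explicit for $\F$,
we need to know the natural endomorphisms of the identity over $\Zh$. We will
show that they extend to homotopy coherent cubes of spectra, where a
contractibility argument forces them to be scalars. By a \emph{central element}
of a category, we will mean a natural endomorphism of its identity functor.

\begin{tparagr}{Cubes of spectra}
For $n \ge 0$, let $\cD_n$ be the stable $\infty$-category of functors from
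the poset of subsets of $\{1, \dots, n\}$ to spectra. We identify $\cD_{n+1}$
with the $\infty$-category of arrows of $\cD_n$, and we will denote by
$\cof : \cD_{n+1} \to \cD_n$ the cofiber functor. Homotopy groups and
Postnikov truncations $\tau_k = \tau_{\le k}$ are taken pointwise. A
\emph{$k$-equivalence} is a morphism inducing isomorphisms on $\pi_i$ for
$i \le k$. By the five lemma, $\cof$ preserves $k$-equivalences.

Let $\cQ_n$ be the full subcategory of the homotopy category of $\cD_n$
consisting of the cubes which are bounded below and whose homotopy groups are
finite. We will say that an object of~$\cQ_n$ is \emph{small} if its values are
finite spectra, and \emph{bounded} if it has finitely many non-zero homotopy
groups. Let $\cA_0$ be the full subcategory of small objects of $\cQ_0$. For
$n \ge 1$, let $\cA_n$ be the full subcategory of $\cQ_n$ consisting of the
arrows whose source is small and whose target is bounded.
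\end{tparagr}

\begin{lemma}\label{lemma:cubes}
Let $n \ge 0$.
\begin{enumerate}
\item For every $k$, every object of $\cQ_n$ receives a $k$-equivalence from a
small object.
\item For $Q$ and $Q'$ in $\cQ_n$, the map
$\Hom(Q, Q') \to \varprojlim_k \Hom(\tau_kQ, \tau_kQ')$ is bijective.
\item The functor $\cof : \cA_{n+1} \to \cQ_n$ is fully faithful.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call \emph{$j$-cell} a cube freely generated by a spectrum $\Sigma^jS/r$,
$r \ge 1$, placed at one vertex. It is small and $j$-connective. Let $Q$ be in
$\cQ_n$. We construct by induction morphisms $A_j \to Q$ whose cofiber $C_j$ is
$j$-connective, where $A_j$ is a finite extension of cells. We start with
$A_j = 0$ for $j$ small enough. Since the groups $\pi_jC_j$ are finite, there
exist a finite sum $P$ of $j$-cells and a morphism $P \to C_j$ which is
surjective on $\pi_j$. Its cofiber $C_{j+1}$ is $(j+1)$-connective, and the
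fiber $A_{j+1}$ of $Q \to C_{j+1}$ is an extension of $P$ by $A_j$. For
$j \ge k + 2$, the morphism $A_j \to Q$ is a $k$-equivalence.

(2) The cube $Q'$ is the homotopy limit of the $\tau_kQ'$. By the Milnor exact
sequence, it suffices to see that the groups $\Hom(\Sigma Q, \tau_kQ')$ are
finite. By the proof of (1), we can replace $\Sigma Q$ by a finite extension of
cells, for which this is clear.

(3) Let $f : A \to B$ and $f' : A' \to B'$ be objects of $\cA_{n+1}$. We show
that
\[ \map(f, f') \to \map(\cof f, \cof f') \]
is an equivalence. Both sides are exact in each variable, and $f$ is an
extension of $A \to 0$ by $0 \to B$. We can thus assume that each of $f$ and
$f'$ has one of these two forms. If $f'$ is $0 \to B'$, the result holds since
$\cof$ is left adjoint to $Y \mapsto (0 \to Y)$. If $f$ and $f'$ are $A \to 0$
and $A' \to 0$, it holds since $\Sigma$ is an equivalence. If $f$ is $0 \to B$
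and $f'$ is $A' \to 0$, the left-hand side is zero. The right-hand side
$\map(B, \Sigma A')$ is a limit of mapping spectra from values of $B$ to values
of $\Sigma A'$, and these are zero by Lemma~\ref{lemma:lin}.
\end{proof}

\begin{lemma}\label{lemma:extend}
For every $n \ge 0$, every central element of $\cA_n$ extends to a central
element of $\cQ_n$.
\end{lemma}

\begin{proof}
Let $\cB$ be $\cQ_0$ if $n = 0$, and the full subcategory of $\cQ_n$ consisting
of the arrows with bounded target if $n \ge 1$. It contains $\cA_n$ and the
bounded objects, and it is closed under homotopy pullbacks. By
Lemma~\ref{lemma:cubes}(1), applied to the source when $n \ge 1$, every object
of $\cB$ receives a $k$-equivalence from an object of $\cA_n$, for every $k$.

Let $z$ be a central element of $\cA_n$ and let $Y$ be a bounded object. Choose
$k$ such that $Y = \tau_kY$, and a $k$-equivalence $\alpha : A \to Y$ with $A$
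in $\cA_n$. The functor $\Hom(-, Y)$ sends $k$-equivalences to bijections, so
there is a unique endomorphism $z_Y$ such that $z_Y\alpha = \alpha z_A$. We
claim that
\begin{equation}\label{eq:extend}
z_Y\beta = \beta z_{A'}
\end{equation}
for every $\beta : A' \to Y$ with $A'$ in $\cA_n$. The fiber of $\alpha$ is
$(k+1)$-connective, and so the projection from the homotopy pullback
$A \times_Y A'$ to $A'$ is a $k$-equivalence. This pullback is in $\cB$. We can
thus find $A''$ in $\cA_n$, a morphism $p : A'' \to A$ and a $k$-equivalence
$q : A'' \to A'$ such that $\alpha p = \beta q$. We have
\[ z_Y\beta q = z_Y\alpha p = \alpha z_Ap = \alpha p z_{A''}
= \beta q z_{A''} = \beta z_{A'}q, \]
and we can cancel $q$. This proves the claim.

By \eqref{eq:extend}, $z_Y$ depends neither on $k$ nor on $\alpha$. If
$\gamma : Y \to Y'$ is a morphism between bounded objects, take $k$ large
enough for both. Equation \eqref{eq:extend} gives
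$z_{Y'}\gamma\alpha = \gamma\alpha z_A = \gamma z_Y\alpha$, whence
$z_{Y'}\gamma = \gamma z_Y$. We have thus defined a central element on bounded
objects.

For $Q$ in $\cQ_n$, the endomorphisms $z_{\tau_kQ}$ are compatible. By
Lemma~\ref{lemma:cubes}(2), they define an endomorphism $z_Q$, natural in $Q$.
If $Q$ is in $\cA_n$, equation \eqref{eq:extend} for the morphisms
$Q \to \tau_kQ$ shows that $z_Q$ is the endomorphism we started with.
\end{proof}

\begin{lemma}\label{lemma:step}
Let $z$ be a central element of $\cQ_n$. There exists a central element $z'$ of
$\cQ_{n+1}$ such that $\cof(z'_Q) = z_{\cof Q}$ for every $Q$ in $\cQ_{n+1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:cubes}(3), this formula defines a central element of
$\cA_{n+1}$. Extend it to $\cQ_{n+1}$ by the previous lemma. The difference
$d_Q = \cof(z'_Q) - z_{\cof Q}$ is natural in $Q$ and vanishes on $\cA_{n+1}$.
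For all $Q$ and $k$, there are $k$-equivalences $Q \to \tau_kQ \leftarrow A$
with $A$ in $\cA_{n+1}$. Since $\cof$ preserves $k$-equivalences, we get
$\tau_k(d_Q) = 0$. Hence $d_Q = 0$ by Lemma~\ref{lemma:cubes}(2).
\end{proof}

\begin{lemma}\label{lemma:contractible}
Let $X$ be a finite spectrum. There exist $n \ge 1$ and a fully faithful
functor $E : \cD_0 \to \cD_n$, sending $\cQ_0$ into $\cQ_n$, such that
$\cof^n E(M) \simeq X \wedge M$ naturally in $M$.
\end{lemma}

\begin{proof}
Let $K$ be a simplicial complex with vertices $1, \dots, n$, where $n \ge 1$.
We regard $K$ as a poset of subsets of $\{1, \dots, n\}$, including the empty
set. For a spectrum $M$, let $M_K$ be the cube obtained by right Kan extension
of the constant diagram on $K$ with value $M$. Its value is $M$ on $K$ and zero
elsewhere. The poset $K$ has an initial object and is thus contractible, so the
constant diagram functor is fully faithful. Kan extension along a full
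inclusion is fully faithful too. Hence so is $M \mapsto M_K$.

The limit of $M_K$ over the non-empty subsets is
$\map(\Sigma^\infty|K|_+, M)$, where $|K|$ is the realization of the simplicial
complex $K$. Choose a base point in $|K|$. The total fiber of $M_K$ is then
$\Sigma^{-1}D(\Sigma^\infty|K|) \wedge M$, and its total cofiber is
\[ \cof^n M_K \simeq \Sigma^{n-1}D(\Sigma^\infty|K|) \wedge M. \]
Since $DX$ is a shift of the suspension spectrum of a finite complex, we can
choose $K$ and an integer $j$ such that
$X \simeq \Sigma^{j+n-1}D(\Sigma^\infty|K|)$. We set $E(M) = (\Sigma^jM)_K$.
\end{proof}

\begin{prop}\label{prop:center}
Every central element of $\widehat{\F}$ is multiplication by a unique element
of $\Zh$.
\end{prop}

\begin{proof}
Let $z$ be a central element of $\widehat{\F}$. The groups of morphisms of
$\cA_0$ are finite, so $z$ restricts to a central element of $\cA_0$. Let $X$
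be a finite spectrum and let $n$ and $E$ be as in the previous lemma. By
Lemmas~\ref{lemma:extend} and~\ref{lemma:step}, this restriction extends to
$\cQ_0$, and there is a central element $z'$ of $\cQ_n$ such that
$\cof^n(z'_Q) = z_{\cof^nQ}$ for every $Q$.

Let $r \ge 1$. Since $E$ is fully faithful, we have $z'_{E(S/r)} = E(e)$ for
some endomorphism $e$ of~$S/r$. Hence $z_{X \wedge S/r} = X \wedge e$. The
canonical morphism $i : S \to S/r$ generates $\pi_0(S/r)$, so that $ei = mi$
for some integer $m$. By naturality,
\[ (X \wedge i)\,z_X = (X \wedge e)(X \wedge i) = m\,(X \wedge i). \]
It follows that $z_X - m\,\id_X$ is divisible by $r$. As $r$ is arbitrary and
the subgroup $\Zh\cdot\id_X$ is closed, $z_X$ is a scalar.

In particular, $z_S$ is multiplication by a unique $\lambda$ in $\Zh$. For
every $X$, the endomorphism $z_{S \vee X} = z_S \vee z_X$ is a scalar, which
can only be $\lambda$. Hence $z_X = \lambda\,\id_X$.
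\end{proof}

\section{Classification of the triangulations of finite spectra}

\begin{paragr}
In this section, $(\Sigma, \Delta)$ is the usual triangulated structure on
$\F$. For $\lambda$ in $\Zh^\times$, we will denote by $\Delta_\lambda$ the
class of $\Sigma$-triangles $(f, g, h)$ of $\F$ such that
$(f, g, \lambda^{-1}h)$ belongs to $\Dh$. By Lemma~\ref{lemma:descent}, we
have $\Delta_1 = \Delta$, and $\Delta_{-1}$ is obtained from $\Delta$ by
changing the sign of the third morphism.
\end{paragr}

\begin{thm}\label{thm:classification}
The map $\lambda \mapsto \Delta_\lambda$ is a bijection from $\Zh^\times$ to
the set of triangulations of $(\F, \Sigma)$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:abstract}, the triangulations of $(\F, \Sigma)$ correspond
bijectively to the natural automorphisms of $\Sigma$ over $\Zh$. Since $\Sigma$
is an equivalence, Proposition~\ref{prop:center} identifies these with the
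elements of $\Zh^\times$. By Theorem~\ref{thm:profinite}, the triangulation
corresponding to $\lambda$ is $\Delta_\lambda$.
\end{proof}

\begin{ex}
Let $\alpha : S^n \to S$ be a morphism with $n > 0$, and let $\lambda$ be in
$\Zh^\times$. As $\pi_nS$ is finite, $\lambda^{-1}\alpha$ is a morphism of
$\F$. Let $(\lambda^{-1}\alpha, g, h)$ be a triangle of $\Delta$.
Multiplication by $\lambda^{-1}$ on $S^n$ defines an isomorphism over $\Zh$
from this triangle to $(\alpha, g, \lambda^{-1}h)$. Hence $(\alpha, g, h)$ is
in $\Delta_\lambda$: the cone of $\alpha$ for $\Delta_\lambda$ is the usual
cone of $\lambda^{-1}\alpha$.

For instance, let $\nu$ be a generator of $\pi_3S \cong \Z/24$ and let
$\lambda$ be congruent to $5$ modulo~$24$. The cone of $\nu$ for
$\Delta_\lambda$ is $S \cup_{5\nu} e^4$. It is not isomorphic to
$S \cup_\nu e^4$, since $5\nu \neq \pm\nu$. In particular, the equivalence of
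Theorem~\ref{thm:unique} cannot in general be chosen to be the identity
functor.
\end{ex}

\begin{rem}
By Proposition~\ref{prop:center}, the natural automorphisms of the identity of
$\F$ are $1$ and $-1$. Twisting $\Delta$ by such an automorphism, as in
\cite{Balmer}, thus only produces $\Delta_1$ and $\Delta_{-1}$.
\end{rem}

We will denote by $\SH$ the homotopy category of all spectra.

\begin{thm}\label{thm:extension}
Every triangulation of $(\SH, \Sigma)$ restricts to a triangulation of
$(\F, \Sigma)$. The triangulations obtained in this way are exactly $\Delta_1$
and $\Delta_{-1}$.
\end{thm}

\begin{proof}
Let $\Delta'$ be a triangulation of $(\SH, \Sigma)$. A spectrum $X$ is finite
if and only if $\Hom(X, -)$ preserves direct sums. By the five lemma, the cone
for $\Delta'$ of a morphism between finite spectra has this property. Hence
$\Delta'$ restricts to a triangulation of $(\F, \Sigma)$, which is
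$\Delta_\lambda$ for some $\lambda$.

We now use comparisons over $\Z$ in $\SH$, from the usual triangulation to
$\Delta'$. A comparison for a morphism with source $S$ is an endomorphism of
$\Sigma S$, that is, an integer. Let $m$ be a comparison for the unit
$\iota : S \to H\Q$. For $r \ge 1$, let $m_r$ be a comparison for the morphism
$r : S \to S$. Since $\iota$ factors through $r$, Lemma~\ref{lemma:square}
gives
\[ m_r - m \in N(r, \iota) = r\Z. \]
On the other hand, $m_r$ and $\lambda$ are two comparisons for $r$ in $\F$,
over $\Zh$. By Lemma~\ref{lemma:coset}, their difference lies in
$N(r) = r\Zh$. Thus $\lambda$ is congruent to $m$ modulo every $r$, and so
$\lambda = m$. An integer which is invertible in $\Zh$ is $1$ or $-1$.

Both values occur, for the usual triangulation of $\SH$ and for its negative.
\end{proof}

Our methods say nothing about phantom maps, and they leave the following
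problem open.

\begin{quest}
Are the usual triangulation and its negative the only triangulations of
$(\SH, \Sigma)$?
\end{quest}

\end{document}
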